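# Independent Sets of Segments and Convex Polygons: A Sublogarithmic Approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Choosing a heaviest subfamily of pairwise disjoint objects is a basic geometric optimization problem. It is now fairly well understood for axis-parallel rectangles. For segments of arbitrary directions there is a quasi-polynomial approximation scheme, but the established polynomial-time guarantees are of the form $n^\varepsilon$. We give, for every fixed $\varepsilon>0$, a randomized polynomial-time $O((\log n)^\varepsilon)$-approximation. It allows arbitrary weights and applies to all $x$-monotone polygons, in particular to segments and convex polygons. The algorithm is a dynamic program over all regions that can be described with $O(\log n)$ bits. Such a region may have almost $\log n$ sides, because each side is named by its rank in a short list of interchangeable objects.

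## 1. Introduction

A family of sets in the plane is *independent* if its members are pairwise disjoint. The maximum weight independent set problem (WMIS) asks for a heaviest independent subfamily of a given weighted family. Correa, Feuilloley, Pérez-Lantero and Soto [8] studied axis-parallel rectangles meeting a diagonal line, as a step towards arbitrary rectangles. They obtained a 2-approximation for WMIS and bounded the ratio between the hitting and independence numbers by 4.

Much of what motivated their work has since been settled. For unweighted rectangles, Mitchell [19] found a constant-factor approximation, and the factor is now $2+\varepsilon$ [11, 12]. With weights, a factor $O(\log\log n)$ is known [4]. Wegner's conjecture is false [3], and a constant bound on the duality gap was recently announced [21]. For unweighted convex polygons with sides in $d$ directions there is an $8d/3$-approximation [14].

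Far less is known when the directions are unrestricted. Hitting sets no longer help, since $n$ pairwise crossing segments may need $n/2$ points. Agarwal and Mustafa [2] gave an $n^{1/2+o(1)}$-approximation for segments, and Fox and Pach [10] improved this to $n^\varepsilon$. Cslovjecsek, Pilipczuk and Węgrzycki [9] obtained $\mathrm{OPT}^\varepsilon$ for connected subgraphs of a planar graph. Adamaszek, Har-Peled and Wiese [1] gave an approximation scheme for weighted polygons, which runs in quasi-polynomial time. Segments are also the subject of the very recent preprint [22], whose results we do not use and have not compared with ours.

### 1.1. Notation and classes of objects

An *object* is a compact connected polygonal set that meets every vertical line in an interval, possibly empty. Segments, convex polygons and $x$-monotone paths are objects. The input consists of $n$ objects with weights $w_a$. Losing a factor 2, we assume that the weights are integers in $[1,n^2]$.

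We enlarge the objects slightly, keeping the intersection graph, so that each is the region between two continuous piecewise linear functions and the $2n$ extreme abscissas are distinct. The graph of the average of the two functions is the *spine* of the object. We divide a bounding box into $2n$ closed vertical *columns*, each with one extreme abscissa in its interior. The *column tree* is a balanced binary tree whose leaves are the columns. Each node stands for the union of its columns.

Logarithms are binary. Fix $0<\varepsilon\le1$ and put
$$L=\lceil\log n\rceil,\qquad Q=L^q,\qquad K=\lceil C/\varepsilon\rceil,\qquad W=\lceil C'L/\varepsilon^2\rceil,\qquad p=20\lceil\log L\rceil/W .$$
Here $q,C,C'$ are large absolute constants, chosen in this order. We assume that $n$ is large; in particular $W\le L^2$. The notation $\tilde O$ hides a power of $L$ whose exponent does not depend on $q$.

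Choose $\eta>0$ so small that, within distance $Q^6\eta$ of a column side, there is no extreme abscissa, and spines and object boundaries having different heights at that side keep their order. Let $X$ contain the extreme abscissas and the numbers $\xi\pm k\eta$, for column sides $\xi$ and $0\le k\le Q^6$. Add $n^2$ *spare* abscissas between any two consecutive ones. Every object gets a *reference point* on its spine, at its own spare abscissa.

### 1.2. Our results

**Theorem 1.** *For every fixed $\varepsilon>0$ there is a randomized algorithm that, with probability at least $1-1/n$, finds an independent set of weight $\Omega(\mathrm{OPT}/(\log n)^\varepsilon)$. Its running time is $n^{O(1/\varepsilon^2)}$ times a polynomial in the input size.*

As in [1], the analysis cuts an optimal solution recursively along balanced curves. A curve with $k$ pieces destroys about a $1/k$ fraction of the weight, but naming its pieces takes $k\log n$ bits. For rectangles, Chuzhoy and Ene [6] shorten such names by using coarse grids. We instead replace each piece by the first object, in a random order, that runs through the same corridor. This resembles compression by shared randomness [16].

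As the corridor of an object narrows, its number of substitutes can be halved only $\log n$ times. Each halving makes the cuts more expensive for $O(\log\log n)$ levels of the recursion. With a budget of $W$ bits, the total loss turns out to be a factor $\exp(O((KL/W+1/K)\log L))\le L^\varepsilon$.

In §2 we give the algorithm. In §3 we prove a separator theorem for pieces whose names have unequal lengths. In §4 we decompose an optimal solution, and in §5 we show that the decomposition can be refined so that its regions have short descriptions.

## 2. An algorithm for WMIS

A *band* assigns a closed vertical interval to every abscissa in some interval. An object *runs through* a band if its spine lies in the band at all these abscissas.

We draw $L^2$ independent uniformly random orders of the objects. A *description* is a sequence of instructions of total length at most a sufficiently large constant times $W$. The bounding box is known at the start, and each instruction may refer to items produced earlier. There are four kinds of instructions.

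1. Name an object, or an abscissa of $X$. This takes $O(L)$ bits.
2. List a subtree of the column tree containing the root. This takes $O(1)$ bits per node.
3. Perform one of the following constructions, for $O(\log L)$ bits:
   - form $\xi\pm k\eta$ for a side $\xi$ of a known node;
   - restrict a spine or a band to an interval;
   - join two curves by a vertical segment at a known abscissa;
   - form the band between two curves, or concatenate two bands.
4. Take the $k$-th object, in one of the random orders, among those running through a known band or among all objects. This takes $\log k+O(\log L)$ bits.

A description *draws* some of its curves and *marks* an independent set of its objects. Each component of the complement of the drawn curves defines a *part*: the set of objects that lie in that component and meet no marked object.

**Description of the algorithm.**

1. *Initialization.* Draw the orders. List all descriptions and all their parts.
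2. *Main loop.* Process the parts $A$ by increasing size. For each description $D$, take the marked objects of $D$ that belong to $A$, together with $\mathrm{sol}(B)$ for all parts $B\subsetneq A$ of $D$. Let $\mathrm{sol}(A)$ be the heaviest of these sets.
3. *Output.* Return $\mathrm{sol}$ of the part consisting of all objects.

**Theorem 2.** *The algorithm returns an independent set, within the time stated in Theorem 1.*

*Proof.* There are $2^{O(W)}$ descriptions, and each is decoded in polynomial time. Objects in different parts of a description are disjoint from each other and from the marked objects. By induction, $\mathrm{sol}(A)$ is an independent subset of $A$. ∎

The rest of the paper bounds the weight of the output. The constructions below belong to the analysis only.

## 3. Separators for curves of unequal cost

In this section curves are polygonal and $x$-monotone.

**Lemma 1.** *Let pairwise disjoint curves $a$ have numbers $x_a\in[0,1]$ and $k_a\ge0$. There is a subfamily $\mathcal N$ with $\sum_{a\in\mathcal N}k_a=O(\sum_a k_ax_a)$ that meets every vertical segment whose curves have total $x$-value at least 1.*

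*Proof.* Chan, Grant, Könemann and Sharpe [5], building on [20], prove the following. If any $h$ columns of a 0–1 matrix have $O(hk^{O(1)})$ distinct rows with $k$ ones, then its weighted covering LP has constant integrality gap. Sweep a vertical line over $h$ of the curves. Each endpoint creates $O(k)$ new sets of $k$ consecutive curves, so the hypothesis holds. ∎

A *ray* of a curve is a vertical segment from one of its endpoints to another curve. A *cut* consists of a set $U$ of curves and some of their rays, at most one per endpoint and direction, all ending on $U$. A *trapezoid* is an open region bounded by two curves and two vertical segments.

**Theorem 3.** *There is a constant $\Lambda$ with the following property. Consider pairwise disjoint curves with endpoints at distinct abscissas, inside a rectangle whose horizontal sides also count as curves, of cost 1 and mass 0. Each curve has a cost $c_a\in\{1,\Lambda,\Lambda^2,\dots\}$ and a mass $\mu_a\in[0,c_a]$. Call it* solid *if $\mu_a=c_a$. Let $R\ge\max c_a$ and $R^2\ge\sum\mu_ac_a$, and let $\nu$ be a probability measure on finitely many points of the rectangle. Then some cut satisfies the following.*

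1. *The cost of $U$ and the mass of the curves met by the rays are $O(R)$.*
2. *The interior of a ray of $s$ meets no solid curve and no curve cheaper than $s$.*
3. *Either* (a) *the cut contains a closed curve whose two open sides, taken modulo 2, have measure at most $9/10$ each; or* (b) *it bounds, and does not enter, a trapezoid of measure more than $9/10$, each open vertical chord of which meets mass at most $R$ and no solid curve.*

*Proof.* **The net.** Apply Lemma 1 with $x_a=\mu_a/c_a$ and $k_a=c_a^2$, and add the two horizontal sides. Process the curves of $\mathcal N$ by decreasing cost. For each of the four vertical half-lines from the endpoints of such a curve, add the first cheaper curve that it meets. We still have $\sum_{\mathcal N}c_a^2=O(R^2)$, and $\mathcal N$ contains all solid curves.

From every endpoint in $\mathcal N$ draw rays up and down to the next curve of $\mathcal N$. This divides the sphere into trapezoids, one of which we take to be the exterior. The rays satisfy item 2. For every $G$,
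$$\text{the curves of cost at most }G\text{ crossing a ray or a chord have mass less than }G.\tag{1}$$
The *nodes* are the curves of $\mathcal N$ and the rays. A ray is adjacent to the two curves at its ends. This is a plane graph whose faces are the trapezoids, each with at most eight edges.

A *walk* moves between adjacent nodes, or jumps between two rays along a curve crossing both. It *uses* the curves that it visits or jumps along, and those whose rays it visits. It *crosses* the curves crossing the rays that it visits. For a power $G$ of $\Lambda$, let $\mathrm{pr}_G$ be the cost of the used curves plus the mass of the crossed curves of cost at most $G$. Repetitions are not counted. The *price* of a walk is $\mathrm{pr}_G$ for the largest cost $G$. A closed walk of price $O(R)$ yields a cut satisfying items 1 and 2.

**Clusters.** A curve of cost $G$ is *near* $z\in\mathcal N$ if it is crossed by a walk from $z$ with $\mathrm{pr}_G\le3G$. Let $s_G(z)$ be the mass of these curves divided by $G$. Let $r(z)$ be the largest $G$ with $\sum_{H\ge G}s_H(z)\ge1/16$, or 0 if there is none. Then
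$$\text{if }G>r(z),\text{ a walk through }z\text{ with }\mathrm{pr}_{G/\Lambda}\le G\text{ crosses mass at most }Gs_G(z)\text{ of cost }G.\tag{2}$$
Indeed, explore the walk from $z$. While all crossed curves of cost $G$ are near $z$, their mass is below $G/16$. By (1), one more ray keeps $\mathrm{pr}_G\le3G$, so the curves crossing it are near $z$ as well.

We now use the primal–dual selection of Jain and Vazirani [17]. Let $T_a$ be the set of $z$ such that $a$ is near $z$ and $c_a\ge r(z)>0$. Take a maximal vector $y\ge0$, indexed by the $z$ with $r(z)>0$, subject to $y(T_a)\le c_a^2$ for all $a$. Summing these constraints with coefficients $\mu_a/c_a$ gives $\sum y_z\le16R^2$. Select pairwise disjoint tight sets $T_a$ greedily, by decreasing cost. The selected curves satisfy $\sum c_a^2\le16R^2$.

Every $z$ with $r(z)>c_z$ lies in a tight set $T_b$, which shares some $z'$ with a selected $T_a$ having $c_a\ge c_b$. Assign $z$ to $a$. There is a walk from $z$ along $b$ to $z'$ with $\mathrm{pr}_{c_b}\le7c_b$. Applying (2) repeatedly gives $\mathrm{pr}_G\le7G$ for all $G\ge c_b$. Hence a walk with $\mathrm{pr}_{c_a}\le10c_a$ joins $z$ to a ray crossed by $a$.

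Give each trapezoid to a most expensive curve on its boundary. The *territory* of $z$ is the union of $z$, its closed trapezoids, and all nodes on their boundaries. We form two kinds of *clusters*.

- If $r(z)\le c_z$, the territory of $z$ is a cluster of radius $c_z$.
- A selected curve $a$ with assigned curves gives a cluster of radius $c_a$. It is the union of their territories, the nodes and jumping arcs of the walks just found, and the arc of $a$ between the extreme rays that it crosses.

The clusters are closed and connected, and they cover the sphere. Their radii $\varrho$ satisfy $\varrho\le R$ and $\sum\varrho^2=O(R^2)$. Each has a *root* $z$ with $r(z)\le\varrho$. Every node of the cluster, and every ray crossed by one of its arcs, is reached from the root by a walk with $\mathrm{pr}_\varrho=O(\varrho)$. If two clusters intersect, then they reach equal or adjacent nodes.

A *chain* is a sequence of clusters in which consecutive ones intersect. It thus yields a walk made of legs, where the $i$-th leg visits the root $z_i$ and has $\mathrm{pr}_{\varrho_i}\le C_1\varrho_i$. The integer $C_1\ge1$ does not depend on $\Lambda$, and we set $\Lambda=8C_1$.

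**Claim.** *The walk of a chain has $\mathrm{pr}_G\le2C_1\sum\varrho_i+G$ for every $G$.*

We use induction on $G$, starting from the trivial case $G=1/\Lambda$. Beyond $C_1\sum\varrho_i$, we must count, for each $H\le G$, the curves of cost $H$ crossed by legs with $\varrho_i<H$.

Split each maximal run of such legs into blocks of total radius at most $H/(4C_1)$, all but the last of total radius at least $H/(8C_1)$. By induction a block has $\mathrm{pr}_{H/\Lambda}\le H$. By (2) it contributes at most $H\min_i s_H(z_i)$.

For a block that is not last, this is at most $8C_1\sum_i\varrho_is_H(z_i)$. Summed over all such blocks and all $H$, this is at most $(C_1/2)\sum\varrho_i$. A last block contributes at most $H/16$. We charge it to a leg of radius at least $H$ next to the run, or to the term $G$ if the run is the whole chain. Leg $i$ receives at most $\varrho_i/4$. This proves the claim.

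**Levels.** We combine level sets, as in [18], with a filling argument in the style of Gromov [15]. Fix a cluster $D_0$. Let $f_D$ be the least total radius of a chain from $D_0$ to $D$, not counting $D$. For $\theta\in[0,R)$, *mark* $D$ if $[f_D,f_D+\varrho_D]$ contains a number $\theta+iR$. By averaging, we can choose $\theta$ so that the marked clusters have total radius $O(R)$.

For $i\ge-1$, let $A_i$ be the union of the clusters with $f_D\le\theta+iR$. It is connected or empty. The pairs $(i,V)$, where $V$ is a component of the complement of $A_i$, form a tree under inclusion. Associate each point with the last pair containing it. The points of one cluster are then associated with one pair and its children.

The boundary of $V$ is connected, because $A_i$ is a connected closed subset of the sphere, and it is covered by marked clusters. Every point of $V\cap A_{i+1}$ is joined to this boundary by a chain of total radius $O(R)$; for $i=-1$, use $D_0$ in place of the boundary. Fix a base point on every node, taking the starting point for a ray. By the claim we can choose a representative node for each pair, and walks of price $O(R)$ that join:

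- each node to the representative of the pair associated with its base point;
- each representative to that of its parent.

Close each edge $e$ of the plane graph into a walk $\gamma_e$ of price $O(R)$, using the walks from its ends to their representatives and the path in the tree between these. Modulo 2, the curves $\gamma_e$ around a trapezoid add up to its boundary.

Suppose that (a) fails for every $\gamma_e$ and every trapezoid boundary, and that (b) fails. Then each $\gamma_e$ has a side $X_e$ whose closure has measure below $1/10$, and every closed trapezoid has measure below $1/10$. The sum modulo 2 of a trapezoid and its at most eight sets $X_e$ has no boundary and misses some point, so it is empty. Adding over all trapezoids counts every $X_e$ twice and shows that the sphere is empty, a contradiction. ∎

## 4. Decomposing an optimal solution

### 4.1. Faces and survivors

Fix an optimal solution $I$. We describe a branching process. At any moment a branch has an open connected *face* $F$ and a set of *survivors*, which are members of $I$ contained in $F$. Every survivor is eventually *harvested* or *discarded*.

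The boundary of $F$ is covered by a set $\partial F$ of pieces, each with a cost. The *fences* are pairwise disjoint arcs of spines. The *links* are vertical segments that join two fences and meet no other. Initially $F$ is the bounding box. Its top and bottom, slightly prolonged, count as fences, and its sides count as links, all of cost $L$. All costs are rounded up to powers of $\Lambda$.

A *round* starts with a face whose survivors have weight $\rho$, and cuts it until every face has weight at most $\rho/Q$. Each resulting face with survivors starts a new round. Rounds are numbered along each branch, and there are $O(L/\log L)$ of them. Within a round we put
$$s=Q^{30},\qquad\delta=\rho/Q^2,\qquad\tau=\rho/Q^3,\qquad\vartheta=\rho/Q^{10}.$$
Weight $O(\rho/L^4)$, summed over all faces produced by the round, is *negligible*.

Each survivor $a$ carries the following data.

- A *value* $\omega_a$, initially $w_a$. We use throughout that $\omega_a\le Lw_a$, which Lemma 6 establishes by induction on time.
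- Two *end nodes* of the column tree, containing its two extreme columns. Both start at the root and only move down. The *core* of $a$ is the union of the columns that it spans outside both end nodes. It is a growing interval, possibly empty.
- An integer *debt*, initially 0.

A survivor is *ordinary* until it is declared *explicit*. It is *ready* at abscissa $x$ if it is explicit, or if its debt is 0 and its core contains $x$.

**Samples.** A set of *obstacles* consists of pairwise disjoint objects and fences. When the spine of a harvested object is a fence, the whole object is the obstacle. A *gap* is a maximal vertical interval avoiding the obstacles, and the *cells* are those of the vertical decomposition.

A *sample of size $h$* takes each survivor with probability $\min(1,hw_a/\rho)$. With high probability it has $\tilde O(h)$ members and, once it is added to the obstacles, each cell meets survivors of weight $\tilde O(\rho/h)$. This follows from a union bound, as a cell is determined by at most four obstacles [7]. We always fix such a sample.

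**Stand-ins.** Let $\emptyset\ne\mathcal D\subseteq\mathcal C$ be sets of objects defined without looking at one of the random orders. The *stand-in* of $\mathcal D$ is its first member in that order. With probability at least $1-n^{-3}$,
$$\text{the stand-in has rank }O(L|\mathcal C|/|\mathcal D|)\text{ in }\mathcal C.\tag{3}$$
A branch will have $O(L)$ steps that choose stand-ins, and its $t$-th such step uses the $t$-th order. We need (3) only $O(nL)$ times. It therefore holds throughout with probability at least $1-1/n$, and we assume so.

### 4.2. Opening a round

Each branch maintains a set $O$ of at most $Q^{13}$ obstacles, including the fences of $\partial F$. Round $r$ opens as follows.

Declare explicit every survivor of weight at least $\rho/(sQ)$. Let $Z_r$ consist of $O$ and a sample of size $s$. Discard the ordinary members of the sample, whose weight is negligible. Then reset $O$ to the fences of $\partial F$.

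For an ordinary survivor $a$, let $\mathrm{core}_r(a)$ be its present core. Let $\mathcal C_r(a)$ be the set of input objects whose spine lies in the same $Z_r$-gap as $a$ at every abscissa of $\mathrm{core}_r(a)$. If this core is empty, or $r=0$, then $\mathcal C_r(a)$ contains all objects. Two ordinary survivors have the same *$r$-type* if they have the same nonempty core and the same $Z_r$-gaps over it.

Cores will grow only through certain vertical segments called *walls*, defined in §4.3. For now we need three of their properties. A branch has at most $Q^{11}$ walls. A survivor meets at most $W$ of them. Every end node of $a$ other than the root is a child of a node containing the abscissa of a wall that $a$ meets.

**Lemma 2.** *After discarding negligible weight, there are $\tilde O(s)$ different $r$-types.*

*Proof.* There are $\tilde O(s)$ cells. There are also $\tilde O(s)$ incidences between cells and walls, since each sampled survivor meets at most $W$ walls and $Q^{13}Q^{11}\le s$. Discard the ordinary survivors that meet more than $M$ cells, or meet a cell incident with more than $M$ walls. Their weight is $\tilde O(\rho)/M$, which is negligible for some $M=\tilde O(1)$.

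Consider the sequences of $k$ consecutive cells traversed, from left to right, by ordinary survivors. A cell has at most two right neighbours. Among the sequences ending in a given cell, at most one is continued to both neighbours. Indeed, at the last place where two such sequences differ, one is above the other. As survivors are disjoint, the upper one cannot continue downwards while the lower one continues upwards.

So the number of sequences grows by $\tilde O(s)$ with each unit of length, and there are $\tilde O(s)$ sequences of length at most $M$. Given the sequence of a survivor, each end node has $O(M^2L)$ possibilities. These data determine its type. ∎

The opening ends with a step concerning the types of the previous round. Put $j=r-1$. For an ordinary survivor $a$ with a $j$-type, let $\mathcal C'_j(a)$ consist of the members of $\mathcal C_j(a)$ whose spines also stay in the $Z_{j+1}$-gaps of $a$ over $\mathrm{core}_j(a)$.

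Split each $j$-type into classes according to $\lfloor\log|\mathcal C'_j(a)|\rfloor$. The top and bottom members of a class are its *guards*. Discard $a$ if the members of its class from $a$ to a guard, inclusive, weigh no more than the bound $\tilde O(\rho/s)$ for one cell. We show in §4.4 that no $j$-type is divided between faces. By Lemma 2, this loss is therefore negligible for round $j$.

At every abscissa of $\mathrm{core}_j(a)$, obstacles of $Z_{j+1}$ now separate a remaining $a$ from both guards. Its $Z_{j+1}$-gap lies between the guards, and hence inside its $Z_j$-gap. Consequently
$$\mathcal C_{j+1}(a)\subseteq\mathcal C'_j(a)\subseteq\mathcal C_j(a).\tag{4}$$
We add to the debt of $a$ the number
$$d_j(a)=\big\lceil\log(|\mathcal C_{j-1}(a)|/|\mathcal C'_j(a)|)+\log L\big\rceil .$$
By (4), the sum telescopes to $\sum_jd_j(a)=O(L)$.

A *$j$-sleeve* of $a$ is a band over $\mathrm{core}_j(a)$ that contains its $Z_{j+1}$-gaps and is contained in its $Z_j$-gaps. The set of objects running through it lies between $\mathcal C_{j+1}(a)$ and $\mathcal C_j(a)$.

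**Lemma 3.** *Given a $(j-1)$-sleeve of $a$ and the ends of $\mathrm{core}_j(a)$, a $j$-sleeve can be described with $O(d_j(a))$ bits. No sleeve is needed if $\mathrm{core}_{j-1}(a)$ is empty.*

*Proof.* For each guard $b$, take the stand-in of $\mathcal C'_j(b)$. This set lies in $\mathcal C_j(b)=\mathcal C_j(a)$, and its size is within a factor 2 of $|\mathcal C'_j(a)|$. By (3), applied in $\mathcal C_{j-1}(a)$, instruction 4 names the stand-in with $O(d_j(a))$ bits. The band between the two stand-ins is a $j$-sleeve. ∎

### 4.3. Preparing a face

Before each cut, add a sample of size $Q^{12}$ to $O$ and discard its ordinary members. Then place walls and perform sweeps, as described below, for as long as possible.

A *wall* is a vertical segment in the face that joins the spines of two survivors at an unused spare abscissa $x$. It *credits* some of the ordinary survivors that it meets.

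- An *advancing* wall credits those having a non-leaf end node containing $x$. Each such node is replaced by its child containing the corresponding extreme column.
- A *paying* wall credits those with positive debt whose core contains $x$. Their debts decrease by 1.

A wall may be placed if the credited survivors have value at least $\vartheta$, and at least a quarter of the value of all survivors meeting it. We multiply the value of every survivor meeting it by $1-p$, and that of every credited survivor also by $1+8p$. The total value does not decrease. A survivor that has met $W$ walls is discarded.

Each survivor is credited $O(L)$ times, so a branch has $\tilde O(Q^{10})\le Q^{11}$ walls.

Suppose that no wall can be placed, and let $\sigma$ be a vertical segment in the face and in the interior of a column. It can be moved to a spare abscissa of that column without changing the survivors that it meets. At most one survivor has an extreme in that column, and if it is ordinary its value is below $\vartheta$. Hence
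$$\omega(\text{survivors meeting }\sigma)\le2\,\omega(\text{survivors ready on }\sigma)+6\vartheta.\tag{5}$$

We need a similar inequality for several segments together. It can fail, because one ready object may meet many of them. For a family $\Sigma$ of at most $L^3$ such segments, let $M(\Sigma)$ be the set of survivors that it meets, and $B(\Sigma)$ the set of those that it meets where they are ready. For a large constant $C_2$, we want
$$\omega(M(\Sigma))\le C_2K\,\omega(B(\Sigma))+\delta.\tag{6}$$

**Lemma 4.** *If no wall can be placed and (6) fails, we can perform a* sweep. *It discards some survivors and* charges *others, multiplying their values by $1+12/K$, and it does not decrease the total value. A branch has at most $Q^3$ sweeps, and each survivor is charged $O(\log L)$ times.*

*Proof.* We keep the survivors partitioned into *groups*, initially one. On every vertical line, the survivors listed from bottom to top will form at most $Q^7$ runs, each within one group.

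Let $\Sigma$ violate (6), and put $B=B(\Sigma)$. We may assume that its segments end on spines. Apply Lemma 1 to the spines of $B$, restricted to their cores for ordinary members, with $x_a=\min(1,\omega_a/\tau)$ and $k_a=1$. The resulting net has $O(\omega(B)/\tau)=\tilde O(Q^3)$ curves and defines $O(1+\omega(B)/\tau)$ trapezoids. Net objects belong to $B$; we leave them untouched and omit them from the counts below.

By (5), the intersection of a segment of $\Sigma$ with a trapezoid meets value at most $3\tau$. All but $2L^3$ of these intersections join the top of the trapezoid to its bottom. Call these *sections*. A survivor is *enclosed* if it lies in a trapezoid, strictly between its leftmost and rightmost sections.

Fix a trapezoid and a group $\Gamma$. Let $X_\Gamma$ be the value of the enclosed members of $\Gamma$ that meet sections. Choose a *median* section, with at most half of this value strictly on either side. Let $y_\Gamma$ be the value of the enclosed members of $\Gamma$ meeting it. Call $\Gamma$ *splittable* if $y_\Gamma\le X_\Gamma/K$. Call the trapezoid *active* if its splittable groups satisfy $\sum X_\Gamma\ge3K\tau$.

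For a group that is not splittable we have $X_\Gamma<Ky_\Gamma$, and we bound $y_\Gamma$ by applying (5) to each run of $\Gamma$ on its median section. The ready survivors counted in this way are of two sorts. Those meeting an outer section have value at most $6\tau$ per trapezoid. The others are enclosed, and each is counted only once overall. The additive errors total $\tilde O(Q^7\vartheta)$.

Thus $\omega(M(\Sigma))$ is at most $O(K)\omega(B)+\delta/2$, plus the sum of $X_\Gamma$ over the splittable groups of active trapezoids. If $C_2$ is large, this last sum is at least $\delta/2$.

In each active trapezoid, discard the survivors meeting the two outer sections. For each splittable $\Gamma$, also discard its enclosed members meeting its median section. The loss is at most $3\sum X_\Gamma/K$. The enclosed members of $\Gamma$ on the two sides of the median become two new groups. In each of them, the members meeting sections have value at least $X_\Gamma/4$. We charge these members in one of the two groups, which repays the loss. On each vertical line, new runs begin only next to net objects. So $Q^3$ sweeps produce at most $Q^7$ runs.

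It remains to choose the side. When a survivor is first charged, it receives as its *label* the abscissa of a section that it meets. For a group $\Gamma$ let
$$\Psi(\Gamma)=\sum_x2^{k_x},$$
where $x$ ranges over the labels in $\Gamma$, and $k_x$ is the largest number of charges received by a member with label $x$. The two new groups have disjoint sets of labels. We charge the one with smaller $\Psi$. Its new $\Psi$ is at most $\Psi(\Gamma)+2L^3$.

During the first $Q^3$ sweeps we therefore have $\Psi\le2L^3Q^3$, and each survivor is charged $O(\log L)$ times. Every sweep charges value at least $\delta/8$. Hence a round has $\tilde O(Q^2)$ sweeps on a branch, and the total never reaches $Q^3$. ∎

### 4.4. Cutting a face

After the preparation, (6) holds for every $\Sigma$. Call a survivor *eligible* if it is ready somewhere. An explicit survivor has cost $c_a=L$. For an eligible ordinary survivor, let $\mathcal D(a)$ consist of the members of $\mathcal C_r(a)$ whose spines stay in the $O$-gaps of $a$ over its present core. Its cost is
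$$c_a=\log\frac{|\mathcal C_{r-1}(a)|}{|\mathcal D(a)|}+\log L+(\text{number of its credits in rounds }r-49,\dots,r).$$
All costs are $O(L)$. Put $m=\delta+\sum\omega_ac_a$, summing over eligible survivors, and $\lambda=W^2/m$. Note that $\lambda\tau\le1$.

Make each eligible $a$ a *provider*, independently with probability $\min(1,\omega_a/\tau)$, and put $\hat\omega_a=\max(\omega_a,\tau)$. We fix an outcome $P$ with the following properties.

- **(P1)** $|P|\le Q^4$ and $\sum_P\hat\omega_ac_a=O(m)$.
- **(P2)** $\omega(B(\Sigma))\le2\hat\omega(B(\Sigma)\cap P)+\delta$ for every family $\Sigma$ as above.
- **(P3)** No cell of $O$ meets two providers.
- **(P4)** The survivors meeting a cell of $O$ or of $Z_r$ that is met by a provider have weight at most $\delta$.

Such an outcome exists. Markov's inequality gives (P1) with probability at least $3/4$. For (P2) there are $e^{O(L^4)}$ possible sets, and each fails with probability at most $e^{-Q/8}$ by Chernoff's bound. The expected number of violations of (P3) is $\tilde O(Q^{12}Q^{-18})$. The expected weight in (P4) is $\tilde O(\rho/Q^9)$.

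The fence of an explicit provider is its spine. For an ordinary provider $a$, take the spine of the stand-in of $\mathcal D(a)$ over the core of $a$, prolonged by $k\eta$ at both ends. Here $1\le k\le Q^6$ is a serial number not used before on the branch. This fence stays in the $O$-gaps of $a$. A link meeting such a gap would meet $a$, so the fence lies in $F$. By (P3), the fences are pairwise disjoint and avoid all other providers.

Apply Theorem 3 to these fences, with masses $\min(\lambda\hat\omega_a,c_a)$, together with the fences of $\partial F$, which we make solid. We shall maintain $c(\partial F)\le C_3W$ for a large constant $C_3$. By (P1), $\sum\mu_ac_a=O(W^2+C_3LW)$. As $C'$ is chosen last, we may take $R=O(W)$ with a constant independent of $C_3$. The measure $\nu$ is chosen as follows.

- If $c(\partial F)\le C_3W/2$, it sits on the reference points of the survivors, in proportion to their weights. In case (b) we add the chord through the median point of the trapezoid, as a link of cost $L$.
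- Otherwise it sits on interior points of the pieces of $\partial F$, in proportion to their costs. In case (b) the trapezoid contains only points of links, and the median link already divides it.

Now multiply the value of every eligible survivor by $1+C_4Kc_a/W\le2$, where $C_4$ is a large constant. Harvest the explicit providers whose fences are in $U$. Discard all other survivors that meet a ray or the chord, or are counted in (P4). Add the new fences of $U$ to $O$.

The new faces are the components of $F$ minus the cut. The curves of $U$ divide the rays inside $F$ into links, each with the cost of the curve to which its ray belongs. For a new face $F'$, the set $\partial F'$ consists of the links along its boundary and the fences touching it.

No $r$-type is divided. Two of its surviving members are joined by a vertical segment in a $Z_r$-gap. If the fence of a provider crossed this segment, then so would the provider, because both members avoid its $O$-gaps. They would then have been discarded.

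**Lemma 5.** *A cut decreases the total value of the survivors and harvested objects by at most $\tilde O(\delta)$. The bound $c(\partial F)\le C_3W$ is maintained, and a round has $O(\log L)$ cuts on each branch.*

*Proof.* Let $\Sigma$ consist of the rays inside $F$ and the chord, shortened so as to avoid the harvested objects at their ends. The fence of every provider in $B(\Sigma)$ is met by a ray or the chord. Its mass is $\lambda\hat\omega_a$, since a provider with $\lambda\hat\omega_a>c_a$ is explicit and solid, and so is avoided by $\Sigma$. Hence
$$\hat\omega(B(\Sigma)\cap P)=O(R/\lambda)=O(m/W).$$
By (P2), (6) and (P4), the discarded value is $O(Km/W)+\tilde O(\delta)$. The multiplication gains $C_4K(m-\delta)/W$, which covers the first term.

Next we show that the new links along one face cost $O(R)$. Fix a cost $G$, and let $n_G$ be the number of curves of $U$ with cost at least $G$. By item 2 of Theorem 3, the links on rays of cost $G$ are edges of the arrangement of these rays and these $n_G$ curves. Decompose a face of this arrangement by vertical segments through the endpoints of the curves and rays. Unless the face is a single trapezoid, each of its trapezoids has such an endpoint on a vertical side. So the face has $O(n_G)$ links, and $\sum_GGn_G=O(R)$.

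An old fence outside $U$ is disjoint from the cut. So is the interior of an old link, unless it lies on a ray from the same endpoint. These exceptional links, and the median link, cost $O(R)$ in total. Therefore $c(\partial F')\le c(\partial F)+O(R)$ for the first choice of $\nu$, and $c(\partial F')\le\frac9{10}c(\partial F)+O(R)$ for the second.

For large $C_3$ the bound is maintained, and the second choice is never made twice in a row. The first choice leaves at most $9/10$ of the weight in each new face. ∎

In particular $|O|=\tilde O(Q^{12})\le Q^{13}$. A round has $\tilde O(Q)$ cuts over all its branches, so the errors $\tilde O(\delta)$ and the discarded sample members are negligible.

### 4.5. Closing a round

Let $F$ be the face that opened the round. Its *inherited sets* are the fences of $\partial F$, the interiors of the links of $\partial F$, and the interiors of the rays drawn from those fences during the round. They are $O(W)$ pairwise disjoint connected sets. By planarity, only $O(W)$ final faces touch three or more of them. We discard the survivors of these faces, which have negligible weight $O(W\rho/Q)$.

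**Lemma 6.** *If $a$ has met $k_a$ walls, then $\omega_a\le L^\varepsilon(1-p)^{k_a}w_a$. At the end of the process, the harvested objects have total value at least $w(I)/2$.*

*Proof.* Consider the largest cost of $a$ in each round. These costs sum to $O(L)$, for the following reasons.

- If $a$ is still ordinary after round $r+1$ opens, then $\mathcal C_{r+1}(a)\subseteq\mathcal D(a)$ at every cut of round $r$, because $Z_{r+1}$ contains $O$. So the logarithms of the ratios telescope.
- There are $O(L/\log L)$ rounds, and each of the $O(L)$ credits is counted in 50 of them.
- An object is explicit for at most 32 rounds, since it would then outweigh its face.

The logarithm of the product of all factors that increase $\omega_a$ is thus
$$O(Lp)+O\!\left(\frac{\log L}K\right)+O\!\left(\frac{KL\log L}W\right)\le\varepsilon\log L .$$
The three terms come from walls, sweeps and cuts.

The total value starts at $w(I)$. Rounds with the same number have disjoint sets of survivors, so all negligible losses together have value $O(w(I)/L^2)$. An object discarded for meeting $W$ walls has value at most $Le^{-pW}w_a\le w_a/L^2$. Nothing else decreases the total. ∎

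## 5. The decomposition has short descriptions

Naming a fence requires sleeves from all earlier rounds. We show that this information is paid for by the walls that its provider meets. We then cut along a few random walls, so that each region meets few of them.

### 5.1. Cutting along random walls

A wall placed in round $j-1$ is subdivided when round $j+2$ opens, at its crossings with the spines and fences of $Z_{j+2}$. The closed segments whose interiors lie in the face being opened are *stakes* of that branch. A survivor meets at most two stakes of each wall. A branch has at most $Q^{11}\tilde O(s)\le Q^{42}$ stakes. A stake is *old* in round $r$ if its wall was placed in round $r-50$ or earlier.

Keep the process of §4 fixed, and choose each stake independently with probability $p/2$. When a round opens, insert the chosen stakes that have just become old, one at a time and in random order. A *chamber* is a component of the current face minus the inserted stakes. A *room* of round $r$ is a chamber present just after these insertions.

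A survivor is *lucky* in round $r$ if the following two conditions hold.

- Before, during and after the insertions, the chamber of its reference point touches the interiors of at most two inserted stakes.
- The survivors meeting its room meet $O(W)$ old stakes altogether.

**Lemma 7.** *For each $r$, the expected weight of the survivors that are not lucky in round $r$ is $O(w(I)/L^4)$.*

*Proof.* We may assume $r>50$. Fix a face $F_0$ that opens round $r-47$, of weight $\rho_0$. All its descendants opening round $r$ have the same old stakes, and each has weight at most $\rho_0/Q^{47}$.

Remove a set $S$ of old stakes from these descendants. The *degree* of a component is the number of stakes of $S$ whose interiors it touches. By Euler's formula,
$$\sum_{\text{components}}(\deg-2)^+\le2|S|\le2Q^{42}.\tag{7}$$
In particular, the degrees that are at least 3 sum to at most $6Q^{42}$. Given the first $k$ insertions as a set, the last one is uniform among them. It therefore creates at most $6Q^{42}/k$ components of degree at least 3 in expectation. The first condition thus fails for expected weight $\tilde O(\rho_0/Q^5)$.

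For the second condition we argue as in the sampling lemma of [7, 13]. Let $S$ contain each old stake with probability $1/W$, and let $\deg(z)$ be the degree of the component of a reference point $z$. By (7), $\mathbb E\deg(z)\le3$ except for survivors of weight $2\rho_0/Q^5$. Fix a non-exceptional $z$, lying in the descendant $F$.

If a stake $b\in S$ meets the component of $z$ determined by $S\setminus\{b\}$, then $b$ counts in $\deg(z)$. Hence the expected number of old stakes meeting the component of $z$ is at most $3W$. It exceeds $6W$ with probability at most $1/2$. The chosen set can be coupled to contain $10\lceil\log L\rceil$ independent copies of $S$. So, with probability at least $1-L^{-10}$, the room of $z$ meets at most $6W$ old stakes.

In that case, every stake counted in the second condition can be reached from $z$ by a connected subset of $F$ that meets at most $8W$ old stakes, namely the room together with one survivor. The set of all stakes reachable by such subsets does not depend on $S$. Each of them counts in $\deg(z)$ with probability at least $W^{-1}(1-1/W)^{8W}=\Omega(1/W)$. So there are $O(W)$ of them. ∎

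### 5.2. Describing the fences

**Lemma 8.** *Let $A$ be a set of providers from round $r$ of one branch, with total cost $O(W)$. Suppose that they meet $N=O(W)$ old stakes. Then their fences can be described with $O(W)$ bits.*

*Proof.* Explicit providers are named directly, so assume that all are ordinary.

We first list the subtree of the column tree formed by all past and present end nodes of members of $A$. An advancing wall makes at most one new node internal in this subtree. Indeed, the nodes that it replaces lie on one root path, and all ancestors of the deepest one were replaced earlier. At most $c(A)+N$ walls have credited members of $A$. So the subtree takes $O(W)$ bits, and any core of a member of $A$ can then be specified with $O(\log L)$ bits.

Put $A_r=A$. For $j=r-1,r-2,\dots$, obtain $A_j$ from $A_{j+1}$ as follows. First remove the members with empty $\mathrm{core}_j$. Then consider the old stakes of the paying walls placed in round $j-1$. While one of them meets three remaining members credited by its wall, their cores have a common abscissa. One of the three cores $\mathrm{core}_j$ is then contained in the union of the other two, and we *drop* its owner.

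Let $a,b$ be two such members. At the stake they lie in the same $Z_{j+2}$-gap, so $b$ is between the guards of $a$ for its $(j+1)$-type. By disjointness it stays between them over the common part of the two cores. Hence $a$ and $b$ have the same $Z_{j+1}$-gaps there, and therefore the same $Z_j$-gaps. A $j$-sleeve of a dropped member is thus obtained by concatenating parts of $j$-sleeves of the other two. This takes $O(\log L)$ bits, and each member is dropped at most once.

We build the sleeves by increasing $j$. For members of $A_j$ we use Lemma 3. We then treat the members dropped at this level, in reverse order of dropping. The total length is $O(c(A)+\sum_j\sum_{a\in A_j}d_j(a))$.

Suppose that $a\in A_j$ exactly for $j\ge j(a)$. The amount $d_j(a)$ entered its debt in round $j+1$, and its debt was 0 when it became a provider. So $\sum_{j=j(a)}^{r-1}d_j(a)$ is at most the number of paying walls that credited $a$ after round $j(a)$. At most $c_a$ of these walls are from the last 50 rounds. Each of the others was placed in some round $j-1$ with $a\in A_j$, and has an old stake meeting $a$. By the dropping rule, each stake is counted for at most two members. Therefore
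$$\sum_j\sum_{a\in A_j}d_j(a)\le c(A)+2N .$$

Finally, the objects running through an $(r-1)$-sleeve of $a$ include $\mathcal D(a)$ and belong to $\mathcal C_{r-1}(a)$. By (3), its stand-in, core and serial number take $O(c_a)$ more bits. ∎

### 5.3. Proof of Theorem 1

To each chamber associate the set of input objects that lie in it and meet no object harvested so far on its branch. Each insertion or cut divides a chamber into smaller ones. Consider such a step in round $r$, and a chamber containing the reference point of a survivor that is lucky in all its rounds. Let $F_r$ be the face that opened the round and $F$ the current face. We draw the following curves.

1. The at most two stakes bounding the room of round $r-1$, the at most two bounding the current room, and the stake being inserted, if any. During the insertions, use the current chamber in place of the current room.
2. The at most two inherited sets of round $r-1$ that touch $F_r$. For $r=1$, draw the box.
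3. The pieces of $\partial F_r$ created in round $r-1$ that meet the room of that round.
4. The pieces of $\partial F$ created in round $r$, and the new fences, rays and chord of the present cut, that meet the current room.

We mark the harvested objects whose spines are drawn.

These curves cover the boundary of the chamber and divide it exactly as the step does. A harvested object meeting the chamber is marked, because a vertical segment inside that object leads from the chamber to its spine. So the sets associated with the smaller chambers are parts of this description.

We check its length. Items 1 and 2 take $O(L)$ bits. The pieces in items 3 and 4 have total cost $O(W)$. A link or ray is determined by the fences at its ends and the fence where its ray starts. The ends of a link belong to the same boundary, and the starting fence has the same cost as the link. A chord is named directly. Any older fence or abscissa that is needed is supplied by item 2 or item 3.

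The remaining fences belong to providers of round $r-1$ or $r$, of total cost $O(W)$. Each of these providers meets the room of its round. Indeed, rays, and vertical segments from a fence to its provider, stay in the face that opened the round and can be taken to avoid all stakes. The second condition of luck and Lemma 8, applied to each of the two rounds, give a description of length $O(W)$.

The algorithm therefore considers every such step. By induction from the end of the process, its output weighs at least as much as the harvested objects that are lucky in all their rounds and meet no chosen stake of their branch.

A harvested object $a$ avoids these stakes with probability at least $(1-p/2)^{2k_a}\ge(1-p)^{k_a}$. By Lemmas 6 and 7, the expected weight of the objects just described is at least
$$\sum_{a\text{ harvested}}(1-p)^{k_a}w_a-O\!\left(\frac{w(I)}{L^3}\right)\ \ge\ \frac{w(I)}{2L^\varepsilon}-O\!\left(\frac{w(I)}{L^3}\right)\ \ge\ \frac{w(I)}{3L^\varepsilon}.$$
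The output does not depend on the choice of stakes. It thus has at least this weight whenever (3) holds throughout, which happens with probability at least $1-1/n$. Theorem 2 gives the running time. ∎

## 6. Discussion

Theorem 1 does not give a constant factor. Whether segments admit a constant-factor approximation, or an approximation scheme, in polynomial time remains open. In our analysis the obstacle is that each bit of information about an object is paid for in $\Theta(\log\log n)$ consecutive cuts.

Monotonicity is also essential to the proof. It gives every object two fixed ends, which the column tree locates with $O(\log n)$ bits. We do not know how to obtain a polylogarithmic factor for arbitrary polygons. Finally, the algorithm uses randomness only through (3), and it would be interesting to remove it.
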